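\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\CZ}{\mathrm{CZ}}
\DeclareMathOperator{\age}{age}

\title{Strongly fillable contact spheres without Liouville fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

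\begin{abstract}
We show that for every $k\ge1$ the sphere $S^{4k+3}$ carries infinitely many homotopically standard contact structures that are strongly fillable but not Liouville fillable. Our examples bound exact symplectic orbifolds. Using the symplectic cohomology of such orbifolds, due to Gironella and Zhou, we prove that a Liouville filling would have the same rational intersection form as the orbifold, up to a hyperbolic summand. This is impossible, because the isotropy groups prevent the determinant of that form from being a square.
\end{abstract}

\maketitle

\section{Introduction}

Contact manifolds are often sorted by the kind of symplectic manifold that they bound. There are implications
\begin{equation}\label{eqn:chain}
\text{Weinstein fillable}\ \Rightarrow\ \text{Liouville fillable}\ \Rightarrow\ \text{strongly fillable}\ \Rightarrow\ \text{tight}.
\end{equation}
None of them can be reversed. In dimension $3$ this is due, in order, to Bowden \cite{Bow}, Ghiggini \cite{Ghi} and Etnyre--Honda \cite{EH}. In higher dimensions it is due to Bowden--Crowley--Stipsicz \cite{BCS2}, Zhou \cite{Zho1} and Massot--Niederkr\"uger--Wendl \cite{MNW}.

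Spheres are the hardest test case, as they have no topology from which to build an obstruction. On $S^3$ the four conditions coincide, by Eliashberg \cite{Eli}. Bowden--Gironella--Moreno--Zhou \cite{BGMZ} proved that on $S^{2n-1}$ the last implication is strict for $n\ge3$ and the first is strict for $n\ge4$. Their work left open whether a sphere can be strongly fillable without being Liouville fillable. To our knowledge, no example was known in any dimension. In this paper we construct such spheres.

Our main tool is the Floer theory of exact orbifold fillings, introduced by Gironella--Zhou \cite{GZ}. Their idea is that curve counts which depend only on a smooth contact boundary can detect the isotropy groups inside a singular filling. They use it to show that certain contact manifolds with a smooth filling have no singular one. We use it in the opposite direction: we start from a singular filling and rule out the smooth ones.

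\subsection{Spheres without Liouville fillings}

\begin{thmintro}\label{thm:spheres}
For every $k\ge1$, the standard smooth sphere $S^{4k+3}$ carries infinitely many pairwise non-contactomorphic contact structures, all in the standard almost contact class, that are strongly fillable but not Liouville fillable. Each of them has an exact orbifold filling.
\end{thmintro}

Together with \cite{BGMZ}, this shows that every implication in \eqref{eqn:chain} is strict on $S^{4k+3}$. The examples can be carried to other manifolds, for instance to all Brieskorn manifolds of these dimensions.

\begin{corintro}\label{cor:general}
Let $F$ be a Weinstein domain of dimension $4k+4\ge8$ whose complex tangent bundle is stably trivial. Then the almost contact class of $\partial F$ contains a contact structure that is strongly fillable but not Liouville fillable.
\end{corintro}

\begin{remark}
We do not settle the question for the spheres $S^{4k+1}$. The intersection form on the even homology of a $(4k+2)$-manifold is always hyperbolic, so our obstruction vanishes there.
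\end{remark}

\subsection{Intersection forms of fillings}

A manifold bounded by a homotopy sphere has a unimodular intersection form. For an orbifold this can fail, since the links of the singular points contribute to the determinant. The next result says that the failure can be a property of the contact boundary. We abbreviate ``asymptotically dynamically convex'' \cite{Laz} to ADC, and we write $H^*_{\CR}$ for Chen--Ruan cohomology.

\begin{thmintro}\label{thm:det}
Let $n\ge4$ be even and let $Y^{2n-1}$ be an ADC contact homotopy sphere. Let $W$ be an exact orbifold filling of $Y$ such that the following holds.
\begin{enumerate}
\item $c_1(W)=0$ and $SH^*(W;\QQ)=0$.
\item $H^*_{\CR}(W;\QQ)$ is supported in degrees $0$ and $n$.
\item The isotropy groups of $W$ are cyclic of odd order.
\end{enumerate}
If $Y$ is Liouville fillable, then the determinant of the intersection form on $H_n(W;\QQ)$ is a square up to sign.
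\end{thmintro}

Nothing is assumed about the Liouville filling. In particular, its first Chern class may be non-zero.

\subsection*{Comparison with earlier work}
In higher dimensions, the known strongly but not Liouville fillable manifolds come from links of quotient singularities \cite{Zho1,GN,Zho4}. The proofs use the fundamental group or the torsion cohomology of the link, and both disappear when the link is surgered to a sphere. Neck-stretching for ADC manifolds is due to Lazarev \cite{Laz} and was developed by Zhou \cite{Zho2}. Zhou \cite{Zho3} proved that smooth fillings with $c_1=0$ of a flexibly fillable manifold all have the same intersection form, and he reports an independent approach for ADC manifolds by Eliashberg--Ganatra--Lazarev. Theorem \ref{thm:det} is a comparison of this kind between an orbifold and an arbitrary smooth filling. The operation $\Theta$ used below is the secondary coproduct, see \cite{CHO}. Stably parallelizable lens spaces go back to \cite{EMSS}.

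\subsection*{Organization of the paper}
We build the orbifolds in \S\ref{S2}. In \S\ref{S3} we compare the Floer theories of two fillings and recover the intersection form from a coproduct. The main results are proved in \S\ref{S4}. Throughout, $n\ge4$ is even, contact structures are cooriented, and Floer and Chen--Ruan cohomology have rational coefficients.

\section{Exact orbifold fillings of spheres}\label{S2}

\subsection{Preliminaries}
An exact orbifold filling $W$ is a Liouville domain in the orbifold category whose boundary is a manifold. Smooth Liouville fillings are a special case. We use the following results from \cite{GZ}.

\begin{enumerate}
\item[(O1)] (\S2.2, \S2.3.) There are finitely many singular points. After a Liouville homotopy, each is the center of a subdomain $\BB/G$, where $\BB\subset\CC^n$ is a ball and $G\subset U(n)$ acts freely on $\partial\BB$. A \emph{twisted sector} is a singular point together with a non-trivial conjugacy class $(g)$ of its group. The group $H^*_{\CR}(W)$ is the sum of $H^*(W)$ and one generator of degree $2\age(g)$ for each twisted sector.
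\item[(O2)] (\S3.5, \S3.6.) There is an exact sequence
\[
\cdots\to H^*_{\CR}(W)\to SH^*(W)\to SH^*_+(W)\xrightarrow{\ \delta\ }H^{*+1}_{\CR}(W)\to\cdots,
\]
which is $\ZZ$-graded if $c_1(W)=0$. It is natural under Viterbo transfer. The transfer on $SH^*$ is an isomorphism for Liouville homotopies and for subcritical handle attachments.
\item[(O3)] (\S4.) $SH^*(\CC^n/G)=0$.
\item[(O4)] (\S2.4, \S3.2--\S3.4.) A map from a connected surface that meets the smooth part of $W$ has trivial isotropy. Hence transversality, gluing and orientations work as for manifolds, provided that no constant curve at a singular point occurs in the compactification.
\end{enumerate}

The degree of a Reeb orbit is $\deg\gamma=\mu_{\CZ}(\gamma)+n-3$. A contact manifold with $c_1=0$ is ADC if there are contact forms $\alpha_1\ge\alpha_2\ge\cdots$ and numbers $D_i\to\infty$ such that the contractible orbits of $\alpha_i$ of period less than $D_i$ are non-degenerate and have positive degree. We need three facts about flexible Weinstein structures in dimension $2n\ge6$.

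\begin{enumerate}
\item[(F1)] An almost complex cobordism with contact negative end and handles of index at most $n$ has a flexible Weinstein structure inducing these handles. Up to Weinstein homotopy, it does not depend on the handle decomposition \cite[Theorems 13.1, 14.3]{CE}.
\item[(F2)] Smooth flexible Weinstein domains have $SH^*=0$ \cite[Theorem 3.2]{MS}.
\item[(F3)] Subcritical and flexible surgeries preserve the ADC property \cite[Theorems 3.15, 3.17, 3.18]{Laz}. For index $2$, one needs a trivialization of $\det_\CC\xi$ that extends over the handle and gives positive degree to the orbits that become contractible. Boundaries of flexible domains with $c_1=0$ are ADC.
\end{enumerate}

\begin{lemma}\label{lemma:quotient}
Let a finite group $Q$ act on a smooth Liouville domain $\widetilde V$, preserving the Liouville form and acting freely on the boundary. If $SH^*(\widetilde V)=0$, then $SH^*(\widetilde V/Q)=0$.
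\end{lemma}

\begin{proof}
Take regular Floer data on $\widetilde V/Q$ with a non-degenerate Hamiltonian $H$ (type (II) in \cite{GZ}), and lift them. An orbit of $H$ is a $Q$-orbit of pairs $(\tilde x,g)$, where $\tilde x$ is a Hamiltonian path with $\tilde x(1)=g\tilde x(0)$. Floer cylinders lift in the same way. In \cite[\S3.5]{GZ}, a cylinder ending at $y$ is counted with weight the order of the isotropy group of $y$. This is the number of its lifts that end at a given lift of $y$. So sending an orbit to the sum of its lifts identifies $CF(H)$ with the $Q$-invariant part of $\bigoplus_{g}CF(\widetilde H,g)$, the sum of the $g$-twisted Floer complexes of $\widetilde V$. The same holds for continuation maps. Over $\QQ$, it follows that $SH^*(\widetilde V/Q)$ is a summand of $\bigoplus_g\varinjlim HF(\widetilde H,g)$.

Each $\varinjlim HF(\widetilde H,g)$ is a unital module over $SH^*(\widetilde V)$, by counting twisted cylinders with one more input as in \cite{Rit}. These curves lie in a manifold and their data need not be invariant. The maximum principle applies because $g$ preserves the radial coordinate. Hence all these modules vanish.
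\end{proof}

\subsection{Lens spaces}
Let $p\equiv1 \pmod n$ be a prime. Let $G=\ZZ/p$ act diagonally on $\CC^n$, with weights the $n$ solutions of $w^n=1$ in $\mathbb F_p$. For example, if $n=4$ and $p=5$ the weights are $(1,2,3,4)$. Since $n$ is even, the weights come in pairs $\pm w$. Thus $G\subset SU(n)$ and
\begin{equation}\label{eqn:age}
\age(g)=n/2\quad\text{for all }g\ne1.
\end{equation}
Let $L=S^{2n-1}/G$ with its standard contact structure $\xi$.

\begin{lemma}\label{lemma:lens}
The complex bundle $\xi$ is stably trivial. Moreover, $L$ has a non-degenerate contact form all of whose Reeb orbits have positive degree, with respect to the trivialization of $\det_\CC\xi$ given by $G\subset SU(n)$.
\end{lemma}

\begin{proof}
Let $v$ be the standard generator of $H^2(L;\ZZ)=\ZZ/p$. The total Chern class of $\xi$ is $\prod_w(1+wv)=1-v^n=1$. The first obstruction $o_j$ to stable triviality lies in $H^{2j}(L;\ZZ)=\ZZ/p$ for some $j<n$, and $c_j=\pm(j-1)!\,o_j$. As $p>n$, it vanishes.

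Use the contact form of an irrational ellipsoid. A Reeb orbit lifts to a path from $z$ to $gz$ on a coordinate circle. Let $\theta_j\in[0,2\pi)$ be the rotation angles of $g$, and let $\phi_j>0$ be those of the flow along this path. Then $\mu_{\CZ}$ is $2\age(g)$ plus the sum of the indices of the rotations by $\phi_j-\theta_j$. The axis containing the orbit contributes a non-negative number. Every other axis contributes at least $-1$, and at least $1$ if $g=1$. By \eqref{eqn:age} we get $\mu_{\CZ}\ge1$, so the degree is at least $n-2$.
\end{proof}

We fix a stable complex trivialization of $\xi$, which makes $L$ stably framed.

\subsection{From lens spaces to spheres}
We want to kill the topology of $L$ by Weinstein handles. In order to apply Lemma \ref{lemma:quotient}, the critical handles must be attached while $G$ still survives in a finite quotient of the fundamental group. Let $c$ be a primitive root modulo $p$, and set
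\[
\Gamma=\langle a,b\mid a^p=1,\ bab^{-1}=a^c\rangle=G\rtimes\ZZ .
\]
The group $G$ injects into the finite quotient $Q=\Gamma/\langle b^{p-1}\rangle$, while imposing $b=1$ kills all of $\Gamma$.

\begin{lemma}\label{lemma:surgery}
There is a stably framed cobordism $C=C_1\cup h$ from $L$ to a homotopy sphere $Y_p$ with the following properties. The cobordism $C_1$ is built on $L$ from handles of index at most $n$, and $h$ is a $2$-handle. Moreover, $\pi_1(L)\to\pi_1(C_1)$ is the inclusion $G\subset\Gamma$.
\end{lemma}

\begin{proof}
The element $b$ acts on $H_{2j-1}(G)=\ZZ/p$ by $c^j$, and $c^j\neq1$ for $1\le j\le n/2$. The Wang sequence gives $H_1(\Gamma)=\ZZ$ and $H_j(\Gamma)=0$ for $2\le j\le n$.

Framed surgery below the middle dimension turns $L\to B\Gamma$ into an $(n-1)$-connected map $Y'\to B\Gamma$. Its trace has handles of index at most $n-1$ and fundamental group $\Gamma$. We have $H_j(Y')=H_j(S^1)$ for $j\le n-2$. Since $H_{n-1}(\Gamma)=0$, the relative Hurewicz theorem for $(B\Gamma,Y')$ shows that every class in $H_{n-1}(Y')$ is spherical.

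By \cite[Theorem 6.6]{KM}, there is a framed cobordism $N$ from $Y'$ to a homotopy sphere. After surgery in its interior, $N$ is $(n-1)$-connected. By duality and the exact sequence of the pair, $H_*(N,Y')$ is $\ZZ$ in degree $2$, free in degree $n$, and zero otherwise. The map $\pi_n(N,Y')\to H_n(N,Y')$ is onto, because $H_n(N)$ and $H_{n-1}(Y')$ consist of spherical classes and $\pi_{n-1}(N)=0$. Represent a basis by immersed $n$-disks. Pushing the double points off the boundary makes them embedded and disjoint. Let $C_1$ be the union of the trace with neighborhoods of these disks, and let $Y_1$ be its positive end. Then $\pi_1(C_1)=\pi_1(Y_1)=\Gamma$.

The remaining part $N_1$ of $N$ is simply connected, and $H_*(N_1,Y_1)$ is a single $\ZZ$ in degree $2$. An embedded $2$-disk in $N_1$ with boundary $b$ generates this group. Let $h$ be its neighborhood. The positive end $Y_p$ of $C_1\cup h$ is simply connected, and what is left of $N$ is a homology cobordism. Hence $Y_p$ is a homotopy sphere.
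\end{proof}

The framing gives $C$ a stable complex structure. As the handles have index at most $n$, it comes from an almost complex structure extending that of the symplectization of $L$. We give $C$ the flexible structure of (F1) and define the exact orbifold filling
\[
W_p=(\BB/G)\cup C .
\]

\begin{prop}\label{prop:Wp}
The orbifold $W_p$ satisfies conditions (1)--(3) of Theorem \ref{thm:det}, and $Y_p$ is ADC. The determinant of the intersection form on $H_n(W_p;\QQ)$ is $\pm p$ up to squares.
\end{prop}

\begin{proof}
Seen from $Y_p$, the handles of $C$ have index at least $n$, so $C$ is $(n-1)$-connected. Thus $\det_\CC TC$ is trivial. Since $H^1(L;\ZZ)=0$, the trivialization agrees on $L$ with the one from $\BB/G$, so $c_1(W_p)=0$. The rational cohomology of $W_p$ lies in degrees $0$ and $n$. With \eqref{eqn:age}, this gives (2). Condition (3) is clear.

The quotient $\Gamma\to Q$ defines a cover of $(\BB/G)\cup C_1$. As $G$ injects into $Q$, this cover is a manifold, namely a union of balls and a cover of $C_1$. Loose charts lift, so it is a flexible Weinstein domain. By (F2) and Lemma \ref{lemma:quotient}, the orbifold $(\BB/G)\cup C_1$ has $SH^*=0$. The handle $h$ is subcritical, so $SH^*(W_p)=0$ by (O2).

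For the ADC property we use another handle decomposition of $C$, as (F1) allows. First attach a $2$-handle along a generator of $\pi_1(L)$. The rest of $C$ is a simply connected cobordism with simply connected ends. Its relative homology lies in degrees $3,\dots,n$ and is free in degree $n$. By \cite{Sma}, it consists of handles of index $3,\dots,n$. Now apply Lemma \ref{lemma:lens} and (F3).

Finally, let $\widehat C$ be $C$ with $Y_p$ coned off. We have $H_n(L)=0$ and $H_{n-1}(L)=\ZZ/p$, so there is an exact sequence
\[
0\to H_n(\widehat C)\to H_n(\widehat C,L)\to\ZZ/p\to0 .
\]
The first map is the adjoint of the intersection form, which therefore has determinant $\pm p$. As $H_n(\widehat C;\QQ)=H_n(W_p;\QQ)$, the last claim follows.
\end{proof}

\section{Floer theory of fillings of ADC spheres}\label{S3}

In this section $Y$ is an ADC homotopy sphere and $X$ is any exact orbifold filling of $Y$, with Liouville form $\lambda$. The completion $\widehat X$ contains the symplectization of $Y$.

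\subsection{Geometric setup}
Take $\alpha_i$ and $D_i$ from the definition of ADC. Passing to a subsequence and rescaling, we may assume $\alpha_{i+1}<\alpha_i/2$. Write $\lambda=r_i\alpha_i$ on the symplectization, and let $X_i\subset\widehat X$ be the domain bounded by $\{r_i=1\}$. Choose an increasing sequence $a_i\to\infty$ with $a_i\le D_i/2$, where $a_i$ is not a period of $\alpha_i$.

Let $h_i(r_i)\ge0$ be a convex function that vanishes on $X_i$ and has slope $a_i$ for $r_i\ge9/8$. Let $H_i=h_i+f_i\geq 0$, where $f_i$ is a small time-dependent perturbation near the non-constant orbits that makes them non-degenerate. This is type (I) in \cite{GZ}. The action is $\cA(x)=-\int x^*\lambda+\int H_i$. It increases from the input of a Floer curve, at $s=+\infty$, to its outputs. Constant orbits have action $0$, and non-constant orbits have action at most $-\hbar_i$ for some $\hbar_i>0$. The perturbation $f_i$ causes error terms in some energy estimates below. We take $f_i$ so small that they are less than $\hbar_i/2$.

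Let $C_i(X)$ be the complex generated by the non-constant orbits of $H_i$. Viterbo transfer gives chain maps $C_i(X)\to C_{i+1}(X)$. Recall that they count continuation cylinders from $H_i$ to a step Hamiltonian that agrees with $H_{i+1}$ near $X_{i+1}$, with outputs among the orbits of $H_{i+1}$. The transfer $SH_+^*(X_i)\to SH^*_+(X_{i+1})$ is an isomorphism and $a_i\to\infty$. Hence
\[
K(X):=\varinjlim C_i(X)\quad\text{has cohomology } SH^*_+(X).
\]

A \emph{test cycle} $Z$ is either a twisted sector or a generic map from a closed oriented manifold to the smooth part of the interior of $X_i$. Test cycles span the dual of $H^*_{\CR}(X)$. By \cite[\S3.2]{GZ}, the number $\langle\delta x,Z\rangle$ counts Floer planes, modulo translation, with input $x$ and with the origin on $Z$. For a twisted sector, this means that the plane is asymptotic at the origin to the corresponding constant loop. We write $\eta(x)=\langle\delta x,q\rangle$, where $q$ is a point with $15/16<r_i(q)<1$.

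Almost complex structures $J$ are chosen of contact type at infinity and cylindrical on $\{3/4\le r_i\le15/16\}$. We will stretch $J$ along the collar $U_i=\{3/4\le r_i\le7/8\}$, keeping it compatible with $\rd\lambda$.

\subsection{The coproduct}
Fix $i$ and drop it from the notation. Let $P$ be a pair of pants with an input $z_0$, outputs $z_1,z_2$, and cylindrical ends. Choose a closed $1$-form $\beta$ on $P$ that equals $\rd t$ on the ends at $z_0,z_2$ and vanishes on the end at $z_1$. Let $\kappa$ be the Hamiltonian term $h\otimes\beta$, with the perturbation $f$ switched on in the ends at $z_0$ and $z_2$. Let $\chi(s)$ be non-increasing, with $\chi=1$ for $s\le-1$ and $\chi=0$ for $s\ge0$. For $S>0$, put
\[
\kappa_0=\kappa+\chi(s+S)H\,\rd t,
\]
where the second term is supported in the end at $z_1$. Define $\kappa_1$ in the same way, with $z_1$ and $z_2$ exchanged, and let $\kappa_\tau=(1-\tau)\kappa_0+\tau\kappa_1$ for $\tau\in[0,1]$. These data equal $H\,\rd t$ near all three punctures, and they are monotone up to the error from $f$. So their solutions satisfy the maximum principle and a uniform energy bound.

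\begin{lemma}\label{lemma:connected}
Let $u$ be a Floer cylinder or a solution on $P$. A component of $u^{-1}\{r\ge15/16\}$ that contains a non-constant output also contains the input. The same holds for the transfer cylinders ending at stage $i$, and for the component containing the origin of a plane through $q$.
\end{lemma}

\begin{proof}
Move the level slightly so that it is regular, and let $\Sigma$ be a component without the input. Near $\partial\Sigma$ the Hamiltonian vanishes and $J$ has contact type, so $\int_{\partial\Sigma}u^*\lambda\le0$. By Stokes' theorem, the energy of $u|_\Sigma$ is at most the total action of the outputs in $\Sigma$ plus the error term. This is negative if one of those outputs is non-constant. For a plane there is no error term, so $u|_\Sigma$ would be constant, which is impossible as $u(0)=q$.
\end{proof}

\begin{lemma}\label{lemma:ends}
There is $S_0$, independent of $X$ and of the choice of $J$ on $X\setminus\{r>7/8\}$, with the following property. If $S\ge S_0$, then no solution with $\tau=0$ has a non-constant output at $z_1$, and no solution with $\tau=1$ has a non-constant output at $z_2$.
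\end{lemma}

\begin{proof}
Suppose that $\tau=0$ and that the output at $z_1$ is non-constant. The map $u$ is $J$-holomorphic on the annulus $[-S,0]\times S^1$ in that end. By the energy bound, one of its circles is mapped to a loop $\sigma$ of length $O(S^{-1/2})$. By Lemma \ref{lemma:connected}, $\sigma$ meets $\{r\ge15/16\}$. So for large $S$ it lies in a fixed compact subset of $\{r>7/8\}$, and $\int_\sigma\lambda=O(S^{-1/2})$. But the action increases from $\sigma$ to the output, so $\int_\sigma\lambda\ge\hbar$. This is a contradiction. The other case is symmetric.
\end{proof}

Fix $S\ge S_0$. Counting rigid pairs $(\tau,u)$ with non-constant asymptotics defines
\[
\Theta_i\colon C_i(X)\to C_i(X)\otimes C_i(X).
\]
A curve with a non-constant output cannot break along a constant orbit lying between the input and that output, for action reasons. Together with Lemma \ref{lemma:ends}, this shows that $\Theta_i$ is a chain map. For the same reasons, increasing $S$ changes it by a chain homotopy.

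\subsection{Neck-stretching}\label{SS:stretch}
We grade the non-constant orbits by $|x|=n-\mu_{\CZ}(x)$, using cappings in the symplectization. This grading does not involve $X$. Since $Y$ is ADC, we have $|x|\le2n-4$. We attach an integer $\iota$ to each of the curves above:
\[
\begin{array}{ll}
\text{Floer cylinders from $x$ to $y$, modulo translation:}&\iota=|y|-|x|-1,\\
\text{transfer cylinders from $x$ to $y$:}&\iota=|y|-|x|,\\
\text{planes from $x$ through $q$, modulo translation:}&\iota=-|x|-1,\\
\text{pairs $(\tau,u)$ from $x$ to $y_1,y_2$:}&\iota=|y_1|+|y_2|-|x|-2n+1.
\end{array}
\]
The virtual dimension of such a curve in $\widehat X$ is $\iota$ plus twice the Chern number of the capped curve. So rigid curves have even $\iota$, and they have $\iota=0$ if $c_1(X)=0$.

We choose the Floer data generically, for all integer neck lengths at once. We also require regularity for the same equations in the symplectization, with additional negative punctures at Reeb orbits. All these curves pass near a non-constant input orbit, so it is enough to perturb $J$ there.

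\begin{lemma}\label{lemma:stretch}
If $J$ is sufficiently stretched along $U_i$, the following holds for the Floer cylinders, planes and pairs of pants of stage $i$, and for the transfer cylinders from stage $i-1$ to stage $i$. Every curve has $\iota\ge0$, and every curve with $\iota=0$ lies in $\{r_i>3/4\}$. For the Floer cylinders, the same amount of stretching works if $J$ is also stretched along $U_{i+1}$ by an arbitrary length.
\end{lemma}

\begin{proof}
Consider a sequence of curves with $\iota\le0$ and fixed asymptotics, along which the length of the neck $U_i$ tends to infinity. The length of the second neck may stay bounded or diverge. By SFT compactness \cite{BEHWZ}, applied to Floer curves as in \cite{CO,Laz,Zho2}, a subsequence converges to a building whose top level lies in the symplectization.

By Lemma \ref{lemma:connected}, all the Hamiltonian asymptotics and the point constraint lie on one connected, possibly broken, curve of the top level. It breaks only along non-constant orbits, say $m$ times. Let $\gamma_1,\dots,\gamma_l$ be the Reeb orbits at its negative punctures. The total energy is at most $\frac98a_i$ plus the error term, and $r_i\ge3/4$ on the neck. So each $\gamma_j$ has period less than $2a_i\le D_i$, and hence $\deg\gamma_j>0$. Adding the dimensions of the regular pieces gives
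\[
0\le\iota-m-\sum_j\deg\gamma_j .
\]
Therefore $\iota=0$ and $l=0$. The building then has no lower levels, so the curves eventually lie in $\{r_i>3/4\}$. As there are finitely many possible asymptotics, the lemma follows.
\end{proof}

Let $\cF^jC_i(X)$ be the span of the orbits with $|x|\ge j$. We filter tensor products by total degree.

\begin{prop}\label{prop:filtration}
Let $X$ and $W$ be exact orbifold fillings of $Y$, with $c_1(W)=0$. The Floer data can be chosen so that the following holds.
\begin{enumerate}
\item We have $K(X)=\bigcup_j\cF^jK(X)$ and $\cF^{2n}K(X)=0$. The differential maps $\cF^j$ to $\cF^{j+1}$, and its leading term gives the complex $K(W)$. In particular, there is a convergent spectral sequence from $SH^*_+(W)$ to $SH^*_+(X)$.
\item The map $\Theta_i$ sends $\cF^jC_i(X)$ to $\cF^{j+2n-1}(C_i(X)\otimes C_i(X))$, and its leading term is the map $\Theta_i$ of $W$.
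\item The map $\eta$ vanishes on $\cF^0C_i(X)$, and on orbits of degree $-1$ it agrees with the map $\eta$ of $W$.
\end{enumerate}
\end{prop}

\begin{proof}
At stage $i$, use the same data for $X$ and $W$ on $\{r_i\ge3/4\}$. Choose the length $R_i$ of the neck $U_i$ inductively, so that Lemma \ref{lemma:stretch} holds for both fillings. Then the curves with $\iota=0$ are the same in both, with the same signs, and all other rigid curves in $\widehat X$ have $\iota\ge2$. This proves (2), (3), and the statement about the differential of each $C_i(X)$.

One step remains. At its input, the transfer to stage $i+1$ uses the structure $J_i$ stretched along both $U_i$ and $U_{i+1}$, whereas $C_i(X)$ is defined by stretching $U_i$ only. So we precompose it with a continuation map that fixes $H_i$ and increases the second neck from length $0$ to $R_{i+1}$. By the last sentence of Lemma \ref{lemma:stretch}, every non-trivial Floer cylinder for a structure on this path has $|y|-|x|\ge1$. If the path is traversed slowly enough, Floer compactness shows that every non-stationary continuation cylinder has $|y|-|x|\geq 1$ too. So this map is the identity plus terms of higher filtration, and for $W$ it is the identity.

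Thus the maps $C_i(X)\to C_{i+1}(X)$ are filtered, and their leading terms are the maps for $W$. Passing to the limit gives (1). The spectral sequence converges because the filtration is exhaustive and terminates.
\end{proof}

\subsection{The intersection form}

\begin{prop}\label{prop:form}
Let $x\in C_i(X)$ be a cycle with $\delta x=1$. Regard $\theta=(\delta\otimes\delta)\Theta_i(x)$ as a bilinear form on test cycles.
\begin{enumerate}
\item If $Z_1,Z_2$ are even-dimensional cycles in the smooth part, then $\theta(Z_1,Z_2)=\varepsilon\,Z_1\cdot Z_2$, for a universal sign $\varepsilon$.
\item If $Z_1,Z_2$ are disjoint test cycles, then $\theta(Z_1,Z_2)=0$.
\item Assume that $c_1(X)=0$ and $|x|=-1$. If $g_1,g_2$ are twisted sectors at one point with cyclic isotropy group, and $g_1g_2\ne1$, then $\theta(g_1,g_2)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a test cycle $Z$, let $m_Z\colon C_i(X)\to C_i(X)$ count Floer cylinders with the point $(0,0)$ on $Z$. For a twisted sector, this point is a puncture asymptotic to the constant loop. The map $m_Z$ is a chain map. Signs below are Koszul signs, which depend only on the parities of the degrees.

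\emph{Step 1.} We claim that
\begin{equation}\label{eqn:step1}
\theta(Z_1,Z_2)=\pm\langle\delta\,m_{Z_1}(x),Z_2\rangle .
\end{equation}
Consider the one-dimensional spaces of pairs $(\tau,u)$ with input $x$, with $z_1$ on $Z_1$, and with a non-constant output at $z_2$. Every component of a limit has a non-constant asymptotic orbit, so (O4) applies. Breakings at the input cancel because $x$ is a cycle. Breakings at $z_2$ contribute a coboundary. Breakings at $z_1$ contribute $(\langle\delta\,\cdot\,,Z_1\rangle\otimes1)\Theta_i(x)$. There are no solutions at $\tau=1$, by Lemma \ref{lemma:ends}.

It remains to identify the count at $\tau=0$. Keeping $J$ fixed, we may take $S$ as large as we like. As in Lemma \ref{lemma:ends}, the annulus in the end at $z_1$ contains a very short loop. The part of $u$ beyond this loop has very small energy and is asymptotic to $Z_1$. By monotonicity it stays near $Z_1$, where $H_i=0$. The same is true for solutions of the equation with $\kappa$ in place of $\kappa_0$, so the two equations have the same solutions. Finally, $\kappa$ is a Floer datum on the cylinder $P\cup\{z_1\}$, and it is homotopic to $H_i\,\rd t$. So the count at $\tau=0$ is cohomologous to $m_{Z_1}(x)$. Applying $\langle\delta\,\cdot\,,Z_2\rangle$ proves \eqref{eqn:step1}.

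\emph{Step 2.} Consider the one-dimensional spaces of Floer planes with input $x$, with the point $(s,t)=(0,0)$ on $Z_1$, and with the origin on $Z_2$. We do not divide by translation. Breakings at the input cancel. Breakings along a non-constant orbit between the two marked points contribute the right side of \eqref{eqn:step1}. The only other degeneration is that the two marked points collide on a plane with input $x$. This cannot happen if $Z_1$ and $Z_2$ are disjoint, which proves (2).

In case (1), take $Z_1$ and $Z_2$ transverse. The collision happens at a smooth point near which $H_i=0$. By the implicit function theorem, such ends correspond to the planes with the origin on $Z_1\cap Z_2$. They contribute $\pm\langle\delta x,Z_1\cap Z_2\rangle=\pm Z_1\cdot Z_2$. This proves (1).

\emph{Step 3.} In case (3), a collision would produce a constant curve at the singular point, and such a curve need not be regular \cite[\S3.7]{GZ}. So we replace Step 2 by another argument. Let $V=\BB/G\subset X_i$ be a small subdomain around this point, and let $\Phi$ be the Viterbo transfer from $C_i(X)$ to a positive complex of $V$.

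Moving the marked point along a transfer cylinder from $s=+\infty$ to $s=-\infty$ gives a homotopy between $\Phi\, m_{g_1}$ and $m^V_{g_1}\Phi$. Here all orbits have negative action, so no constant curves occur. Curves between orbits of $V$ stay in $\widehat V$ by the integrated maximum principle \cite[Lemma 2.2]{CO}. With (O2), we get
\[
\langle\delta\,m_{g_1}(x),g_2\rangle=\pm\langle\delta\,m^V_{g_1}(\Phi x),g_2\rangle .
\]
The complex of $V$ splits according to free homotopy classes of loops, which are the elements of $G$. The right side involves only the component of $\Phi x$ in the class $g_1g_2\neq1$. By (O3), $SH^{-1}_+(V)\cong H^0_{\CR}(V)$ lies in the trivial class. So that component is exact once the slope on $V$ is large, and the right side vanishes. Now \eqref{eqn:step1} gives (3).
\end{proof}

\section{Non-existence of Liouville fillings}\label{S4}

\subsection{The determinant}

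\begin{proof}[Proof of Theorem \ref{thm:det}]
Since $SH^*(W)=0$, the map $\delta$ identifies $SH^*_+(W)$ with $H^{*+1}_{\CR}(W)$. So $SH_+^*(W)$ is spanned by the class $x_0=\delta^{-1}(1)$ in degree $-1$ and by $M=\delta^{-1}H^n_{\CR}(W)$ in degree $n-1$.

Let $X$ be a smooth Liouville filling of $Y$, and write $E=SH^*_+(X)$. The degrees $-1$ and $n-1$ are both odd, so the spectral sequence of Proposition \ref{prop:filtration} degenerates. Hence $E=\cF^{-1}E$ is concentrated in odd degree. The subspace $E'=\cF^{n-1}E$ is canonically isomorphic to $M$, and $E/E'$ is spanned by a class $x$ with leading term $x_0$. By Proposition \ref{prop:filtration}(3), we have $\eta(x)=1$ and $\eta(E')=0$.

So $\delta x$ is invertible in the ring $H^*(X;\QQ)$. It is killed by the unital ring map $H^*(X;\QQ)\to SH^*(X)$ of \cite{Rit}, which forces $SH^*(X)=0$. Therefore $\delta\colon E\to H^*(X;\QQ)$ is an isomorphism, and it maps $E'$ onto $H^{>0}(X;\QQ)$. In particular, the rational homology of $X$ lies in even degrees. After adding an element of $E'$ to $x$, we may assume $\delta x=1$. We obtain an isomorphism
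\[
\phi\colon H^n_{\CR}(W)\xrightarrow{\ \delta^{-1}\ }M\cong E'\xrightarrow{\ \delta\ }H^{>0}(X;\QQ).
\]

Represent $x$ by a cycle in $\cF^{-1}C_i(X)$. Its leading term is a cycle in $C_i(W)$ that represents $x_0$. By Proposition \ref{prop:filtration}(2), the class of $\Theta_i(x)$ lies in $\cF^{2n-2}(E\otimes E)=E'\otimes E'$, and it corresponds to the class of $\Theta_i(x_0)$ in $M\otimes M$. So the forms of Proposition \ref{prop:form} for $X$ and $W$ are related by
\[
\theta_X=(\phi\otimes\phi)\,\theta_W .
\]

By Proposition \ref{prop:form}(1), $\varepsilon\theta_X$ is the intersection form on $H_{>0}(X;\QQ)$. This form is symmetric. As $\partial X$ is a homotopy sphere, it is unimodular on integral homology modulo torsion. Hence $\theta_W$ is symmetric, and its determinant is a non-zero square up to sign.

The dual of $H^n_{\CR}(W)$ is spanned by the twisted sectors and by $H_n(W;\QQ)$. The classes of $H_n(W;\QQ)$ can be represented away from the singular points. By Proposition \ref{prop:form}, $\theta_W$ is the orthogonal sum of $\varepsilon$ times the intersection form on $H_n(W;\QQ)$ and a form on the twisted sectors, in which $g$ pairs only with $g^{-1}$. The isotropy groups have odd order, so $g\ne g^{-1}$. The determinant of the second form is therefore
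\[
\pm\prod_{\{g,g^{-1}\}}\theta_W(g,g^{-1})^2 .
\]
So the determinant of the intersection form on $H_n(W;\QQ)$ is also a square up to sign.
\end{proof}

\subsection{Spheres}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
Let $n=2k+2$, and let $d$ be the order of the framed bordism group in dimension $2n-1$, which is finite. There are infinitely many primes $p\equiv1\pmod n$. So we can find $d$ distinct such primes $p_1,\dots,p_d$, as large as we like, for which the spheres $Y_{p_j}$ have the same framed bordism class. Then $\Sigma=Y_{p_1}\#\cdots\#Y_{p_d}$ is framed null-bordant, and its framing induces the stable complex structure of its contact structure.

Give $-\Sigma$ the almost contact structure for which $\Sigma\#(-\Sigma)$ is the standard almost contact sphere. Its stable complex structure comes from the opposite framing, which is null-bordant too. The filling theorem of \cite[Theorem 1.2]{BCS1} says that an almost contact manifold is Stein fillable when its class in a certain bordism group vanishes. For a homotopy sphere, that group is the bordism group of $(n-1)$-connected stably complex manifolds, so a framed null-bordism suffices. Thus $-\Sigma$ bounds a Weinstein domain $F_0$, which we take to be flexible by (F1). The domain $F_0$ is $(n-1)$-connected and its intersection form is unimodular.

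Consider the boundary connected sum
\[
W=W_{p_1}\natural\cdots\natural W_{p_d}\natural F_0 .
\]
Its boundary $Y$ is the standard smooth sphere, with a contact structure in the standard almost contact class. By Proposition \ref{prop:Wp}, (O2), (F2) and (F3), all hypotheses of Theorem \ref{thm:det} hold. The determinant of the intersection form of $W$ is $\pm p_1\cdots p_d$ up to squares. So $Y$ is not Liouville fillable.

The link of an isolated singularity is strongly filled by a resolution, see \cite{McL}. Replacing each subdomain $\BB/G$ of $W$ by such a filling, suitably scaled, gives a strong filling of $Y$.

If two of these orbifolds fill the same contact manifold, then their groups $SH^*_+$ are isomorphic by Proposition \ref{prop:filtration}, since both have $c_1=0$. The dimension of $SH^*_+(W)\cong H^{*+1}_{\CR}(W)$ is finite and at least $p_1$. Letting the primes grow gives infinitely many distinct contact structures.
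\end{proof}

\subsection{Other manifolds}

\begin{proof}[Proof of Corollary \ref{cor:general}]
By (F1) we may assume that $F$ is flexible. Let $W$ be as in the previous proof. Then $\partial(F\natural W)$ is strongly fillable, and it is $\partial F$ as an almost contact manifold.

The stably framed manifold $\partial F$ has an $(n-1)$-connected framed cobordism to a homotopy sphere, by \cite[Theorem 6.6]{KM} and interior surgery. By \cite{Wal}, this cobordism is built on $\partial F$ from handles of index at most $n$. So $F$ extends to a flexible domain $F'$ whose boundary is a homotopy sphere. As with $F_0$ above, $F'\natural W$ satisfies the hypotheses of Theorem \ref{thm:det}, and its determinant is not a square up to sign. Hence $\partial(F'\natural W)$ is not Liouville fillable. There is a Weinstein cobordism from $\partial(F\natural W)$ to $\partial(F'\natural W)$, so $\partial(F\natural W)$ is not Liouville fillable either.
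\end{proof}

\end{document}
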